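\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\spr}[2]{\langle #1 , #2 \rangle}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Generic failure of exponential dynamical localization]
{Generic failure of exponential dynamical localization beyond acceleration one}
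\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Quasiperiodic Schr\"odinger operator, dynamical localization, acceleration}
\subjclass[2020]{Primary 81Q10; Secondary 37D25, 47B36}

\begin{abstract}
We prove that, for every Diophantine frequency, a Baire generic analytic
potential with positive Lyapunov exponent has exponential dynamical
localization in expectation if and only if its acceleration never exceeds one.
In particular, for $\lambda>1$ a generic small analytic perturbation of the
almost Mathieu potential $2\lambda\cos 4\pi\theta$ destroys this property,
although Anderson localization persists.
\end{abstract}

\maketitle

\section{Introduction}

Anderson localization is a statement about one eigenfunction at a time.
Physical consequences such as the exponential decay of correlations in the
electron gas \cite{ag} are derived from a bound on all eigenfunctions at once.
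For an ergodic Schr\"odinger operator $H$ on $\ell^2(\Z)$, let $\mu_{0,k}$ be
the spectral measure of the pair $\delta_0,\delta_k$. For a Borel set
$J\subseteq\R$ put
\be\label{gamma}
 Q_J(k)=\EE\,|\mu_{0,k}|(J),\qquad
 \gamma(J)=\liminf_{k\to\infty}\Big(-\frac{\ln Q_J(k)}{k}\Big).
\ee
If $H$ has an orthonormal basis of eigenfunctions $\varphi_s$ with eigenvalues
$E_s$, then $Q_J(k)=\EE\sum_{E_s\in J}|\varphi_s(0)\varphi_s(k)|$. The property
$\gamma(J)>0$ is called \emph{exponential dynamical localization in
expectation} (EDL) in $J$. For $J=\R$ it implies that
$\EE\sup_t|\spr{\delta_0}{\E^{-\I tH}\delta_k}|$ decays exponentially.

For random potentials EDL goes back to \cite{ks,a94}. Jitomirskaya and Kr\"uger
\cite{jk} introduced the rate $\gamma$ and proved that it is positive for the
supercritical almost Mathieu operator. They raised the problem of proving the
same for other quasiperiodic operators with positive Lyapunov exponent, and
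asked whether $\gamma$ can be identified with the minimal Lyapunov exponent. We
show that for general analytic potentials neither is possible, and we find the
generic boundary between EDL and its failure.

Fix $h>0$. Let $\cA$ be the real Banach space of bounded holomorphic
$1$-periodic functions on $|\Im\theta|<h$ that are real on $\R$, with the
supremum norm $\|\cdot\|_h$. For $v\in\cA$ consider
\be
 H_{v,\theta}u(n)=u(n+1)+u(n-1)+v(\theta+n\alpha)u(n).
\ee
Here $\EE=\int_0^1d\theta$, and the spectrum is denoted by $\Sigma$. Throughout,
$\alpha$ is a fixed Diophantine number: for some $\kappa,\tau>0$,
\be\label{dc}
 \|n\alpha\|:=\dist(n\alpha,\Z)\geq\kappa|n|^{-\tau},\qquad n\neq0.
\ee
Let $L(E,y)$ be the Lyapunov exponent of $H_{v,\theta+\I y}u=Eu$, and let
$L(E)=L(E,0)$. Avila's \emph{acceleration} \cite{av} is the nonnegative integer
\be
 \omega(E)=\lim_{y\downarrow0}\frac{L(E,y)-L(E)}{2\pi y}.
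\ee
For the almost Mathieu potential $2\lambda\cos2\pi\theta$ with $\lambda>1$ it
equals one on $\Sigma$.

The closest earlier results are these.
\begin{enumerate}
\item For that potential, Jitomirskaya, Kr\"uger and Liu \cite{jkl} showed that
 the limit in \eqref{gamma} exists for $J=\R$ and equals $\ln\lambda$. Ge, You
 and Zhou \cite{gyz} proved EDL for long-range operators with a large cosine
 potential.
\item For analytic $v$ with $L>0$, Anderson localization \cite{bg} and dynamical
 localization \cite{bj00} were first obtained for almost every frequency.
\item For a fixed Diophantine frequency and large analytic potentials, Eliasson
 \cite{el} proved pure point spectrum, and Cao, Shi and Zhang \cite{csz} proved
 Anderson localization.
\item Ge and Jitomirskaya \cite{gj} have recently proved that for every
 nonconstant analytic $v$, every Diophantine $\alpha$, and all $\theta$ outside
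 a set of Hausdorff dimension zero, the spectrum in $\{L>0\}$ is pure point and
 each eigenfunction decays exactly at the rate $L(E)$.
\item For the one-dimensional Anderson model, Macera \cite{ma} showed that
 $\gamma$, while positive, can be smaller than the minimal Lyapunov exponent.
\end{enumerate}

In view of (1) and (4), one might expect EDL whenever $L>0$. Our main result
says otherwise.

\begin{theorem}\label{thm:main}
There is a dense $G_\delta$ set $\cR\subseteq\cA$ with the following property.
Let $v\in\cR$, and suppose that $L(E)>0$ and $\omega(E)\geq2$ for some $E$. Then
$\gamma(J)=0$ for every open interval $J$ containing $E$, and
\be\label{fail}
 \limsup_{k\to\infty}\frac1k\ln\int_0^1\sup_{t\in\R}
 |\spr{\delta_0}{\E^{-\I tH_{v,\theta}}\delta_k}|\,d\theta=0.
\ee
\end{theorem}

The same tools show that the condition $\omega\geq2$ is sharp.

\begin{theorem}\label{thm:one}
Let $v\in\cA$. If $L>0$ and $\omega\leq1$ on a compact set $J$, then
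$\gamma(J)>0$.
\end{theorem}

Thus, \emph{for $v\in\cR$ with $L>0$ on $\Sigma$, EDL holds if and only if
$\omega\leq1$ on $\Sigma$.} The hypothesis of Theorem~\ref{thm:main} holds on
nonempty open subsets of $\cA$, so the theorem is not vacuous. This was shown by
Li, Wang, Wang and Zhou \cite{lwwz}; see also \cite{lwx}. We give a short
independent argument, which yields full neighborhoods and hence the following.

\begin{corollary}\label{cor:main}
Let $\lambda>1$ and let $p\geq2$ be an integer. For $f$ in a dense $G_\delta$
subset of a neighborhood of $0$ in $\cA$, the potential
$v(\theta)=2\lambda\cos2\pi p\theta+f(\theta)$ has $L(E)\geq\frac12\ln\lambda$
for all $E$ and Anderson localization for almost every $\theta$, but it
satisfies \eqref{fail}. In particular $\gamma(\R)=0$.
\end{corollary}

For $f=0$ this is the almost Mathieu operator with frequency $p\alpha$, for
which $\gamma(\R)=\ln\lambda$.

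The mechanism is as follows. Two states localized at distance $k$ are coupled
with a strength of at least $\E^{-C_0k}$, and they mix when their energies agree
to this precision. If their energies, as functions of $\theta$, agree to order
$m$ at some point, then they mix on a set of phases of measure about
$\E^{-C_0k/m}$. When $\omega\geq2$, a third eigenvalue curve is available at the
same energy. We use an avoided crossing with it to turn a contact of order $m$
into one of order $m+1$, at the price of an arbitrarily small analytic
perturbation. This step is inspired by the construction of homoclinic tangencies
of arbitrarily high order by Gonchenko, Turaev and Shilnikov \cite{gts}.

Eigenvalue curves and their avoided crossings have been used since
\cite{si,fsw}; see also \cite{gs,csz}. Resonances were turned into lower bounds
for $Q_\R$ in \cite{jkl}. Our use of Lagrange interpolation follows \cite{j99}.
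The principle that an energy carries $2\omega(E)$ resonant phases appears in
\cite{hs,gj}, and we prove the finite-scale version that we need.

Genericity is meant only in the sense of Baire. Theorem~\ref{thm:main} does not
decide whether EDL can fail for a trigonometric polynomial. It also leaves open
the optimal subexponential bound for $Q_J$, and the value of the $\limsup$
corresponding to \eqref{gamma}.

\bigskip

The proof of Theorem~\ref{thm:main} has three parts. In Section~\ref{sec:red}
we describe operators governed by finitely many eigenvalue curves and show that
these curves can be deformed independently. In Section~\ref{sec:tan} we create
tangencies and derive tunneling from them. In Section~\ref{sec:wells} we show
that the description applies whenever $L>0$. Sections~\ref{sec:one} and
\ref{sec:open} contain the proofs of Theorem~\ref{thm:one} and
Corollary~\ref{cor:main}. We use the following standard facts, in which $A_n$
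denotes the $n$-step transfer matrix.
\begin{itemize}
\item[(F1)] The function $L(E,\cdot)$ is even, convex and piecewise affine with
 slopes in $2\pi\Z$. It is affine near every $y$ at which the cocycle is
 uniformly hyperbolic. In particular $\omega=0$ outside $\Sigma$ \cite{av}.
\item[(F2)] The exponent $L$ is jointly continuous in $(v,E,y)$ \cite{bj02,jks},
 and $\frac1n\ln\sup_\theta\|A_n(\theta)\|\to L$ \cite{fu}.
\item[(F3)] If the cocycle at $(E,y)$ is not uniformly hyperbolic, then for some
 $\theta$ the equation $H_{v,\theta+\I y}\psi=E\psi$ has a solution with
 $\psi(0)=1$ and $|\psi|\leq2$. This applies to $y=0$ and $E\in\Sigma$
 \cite{ss,jo}.
\item[(F4)] The product $\prod_{|n|\leq N}|2\sin\pi(\theta-n\alpha)|$, with its
 smallest factor omitted, equals $\E^{o(N)}$ uniformly in $\theta\in\R$. See
 \cite{j99,aj}, and \cite[Lemma 2.2]{gj} for this form.
\end{itemize}

\section{Reduction to finitely many eigenvalue curves}\label{sec:red}

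We absorb the reference energy into the potential, which we then call $w$, and
work near energy zero. The Lyapunov exponent plays no role in this section or
the next.

Our estimates are asymptotic. A parameter $\ell$, the \emph{scale}, runs through
a sequence tending to infinity, and $\rho=\E^{-\ell}$. All objects, including
potentials and phases, may depend on $\ell$ unless they are called constant.
Potentials stay bounded in $\cA$. Statements are meant for large $\ell$, and
bounds are uniform in $\theta$, in lattice sites and in other running variables.
A quantity is
\begin{itemize}
\item \emph{tempered} if it is $O(\rho^{-A})$ for some constant $A$,
\item \emph{visible} if its reciprocal is tempered,
\item \emph{negligible} if it is $O(\rho^A)$ for every constant $A$.
\end{itemize}
An integer $n$ is \emph{short} if $n=O(\ell)$ and \emph{long} if
$|n|/\ell\to\infty$. Along a subsequence, any given quantity is visible or
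negligible, and any given integer is short or long. We write $B$ for tempered
quantities, $\eps$ for negligible ones, and $c,C$ for positive constants; all of
them may change from line to line. A statement holds for \emph{small visible} $r$
if it holds for every visible $0<r\leq\rho^A$, where the constant $A$ may depend
on all earlier choices.

A function is \emph{regular} if it is holomorphic and tempered on a complex ball
of visible radius, and real at real points. By Cauchy's estimates its derivatives
of any fixed order are regular. Hence the inverse and implicit function theorems
hold in this class whenever the relevant Jacobian has a tempered inverse.

A matrix indexed by a subset of $\Z$ is \emph{tame} if its entries are bounded by
$B\E^{-c|n-n'|}$. Products of tame matrices are tame. We say that an operator has
a tame inverse \emph{on} $X$ if its restriction to $\ell^2(X)$ does. This property
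survives a perturbation with entries bounded by $\delta\E^{-c|n-n'|}$ for small
visible $\delta$. To see this, sum the Neumann series in the submultiplicative
norm $\sup_n\sum_{n'}|G(n,n')|\E^{c|n-n'|/2}$.

\begin{definition}
A \emph{box} for the potential $w$ and the phase $z\in\R/\Z$ is a finite interval
of integers $\Lambda=(-N_-,N_+)$, with $N_\pm>0$ long, such that $H_{w,z}$ has a
tame inverse on $\Lambda\setminus\{0\}$.
\end{definition}

Let $(x,E,w')$ lie in a ball of small visible radius around $(0,0,w)$. There is a
unique $\phi$ supported in $\Lambda$ with $\phi(0)=1$ and $(H_{w',z+x}-E)\phi=0$
on $\Lambda\setminus\{0\}$. It satisfies $|\phi(n)|\leq B\E^{-c|n|}$. The regular
function
\[
 g(x,E;w')=w'(z+x)-E+\phi(1)+\phi(-1)
\]
is the Schur complement of $(H_{w',z+x}-E)|_\Lambda$ onto the site $0$. We omit
$w'$ when it is clear. The derivative of $g$ with respect to the potential at the
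site $n$ is $\phi(n)^2$. In particular $\partial_Eg=-\sum_n\phi(n)^2\leq-1$ at
real points. If $g(0,0;w)$ is negligible, the implicit function theorem gives
\be\label{curve}
 g(x,E;w')=U(x,E;w')\,\big(e(x;w')-E\big),
\ee
where $e$, $U$ and $1/U$ are regular and $U>0$ at real points. We call $e$ the
\emph{eigenvalue curve} of the box.

The choice of box hardly matters. Let $\tilde\Lambda$ be another box. If the
right endpoints agree, then $\phi(1)=\tilde\phi(1)$. Otherwise
$\phi(1)-\tilde\phi(1)$ is the Wronskian of $\phi$ and $\tilde\phi$, which can be
evaluated at the nearer right endpoint. The same holds on the left. Thus, on a
ball of visible radius,
\be\label{compare}
 |g-\tilde g|\leq B\E^{-cN}\qquad\text{if }
 \Lambda\cap(-N,N)=\tilde\Lambda\cap(-N,N).
\ee
So each Taylor coefficient of $g$ or $e$ is independent of the box up to a
negligible error.

\begin{definition}
Phases $z_1,\dots,z_d$, with $d\geq1$ constant, are \emph{independent} if for
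some visible $r_0$ and some long $N_0$
\be\label{indep}
 \|z_i-z_j-n\alpha\|\geq r_0\qquad\text{whenever }|n|\leq N_0,\ (i,n)\neq(j,0).
\ee
Put $S(\theta,r)=\{n:\ \|\theta+n\alpha-z_j\|<r\text{ for some }j\}$. We call
$(w;z_1,\dots,z_d)$ a \emph{chart} if the phases are independent and, for small
visible $r$, the operator $H_{w,\theta}$ has a tame inverse on
$\Z\setminus S(\theta,r)$, uniformly in $\theta$.
\end{definition}

The constants in the tame bound may depend on the choice of $r$. For
$r\leq r_0/2$ the points of $S(\theta,r)$ are more than $N_0$ apart. In a chart,
for small visible $r$, the interval between the two neighbors of a point
$n\in S(\theta,r)$, translated by $-n$, is therefore a box for $\theta+n\alpha$.
In particular each $z_j$ has a box.

Fix any boxes $\Lambda_j$ for the phases of a chart, with corresponding functions
$\phi_j$ and $g_j$. We say that $z_j$ has \emph{order} $\nu_j$ (a constant) if the
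Taylor coefficients of $g_j(\cdot,0;w)$ of degree less than $\nu_j$ are negligible
and the one of degree $\nu_j$ is visible. Then, on a disc of small visible radius,
\be\label{order}
 g_j(x,0;w)=x^{\nu_j}q_j(x)+O(\eps),\qquad q_j\text{ and }1/q_j\text{ regular}.
\ee
If $\nu_j\geq1$, we write $e_j$ and $U_j$ for the functions in \eqref{curve}. The
chart is \emph{simple} if all orders equal one.

\begin{lemma}\label{lem:schur}
Let $r$ be small visible, and then let $\delta$ be small visible. Put
$S=S(\theta,r)$, and for $n\in S$ write $\theta+n\alpha=z_{j(n)}+x_n$ with
$|x_n|<r$. If $|\zeta|,|E|,\|w'-w\|_h\leq\delta$, then $H_{w',\theta+\zeta}-E$ has
a tame inverse on $\Z\setminus S$, and its Schur complement onto $S$ is
\be\label{schur}
 \cJ=\diag\big(g_{j(n)}(x_n+\zeta,E;w')\big)+W,\qquad
 |W(n,n')|\leq\eps\,\E^{-c|n-n'|}.
\ee
If $S'\subseteq S$ and $\cJ$ has a tame inverse on $S\setminus S'$, then
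$H_{w',\theta+\zeta}-E$ has a tame inverse on $\Z\setminus S'$.
\end{lemma}

\begin{proof}
The first claim is the stability of tame inverses. It shows that $\cJ$ is tame.
Since distinct points of $S$ are a long distance apart, the off-diagonal entries
obey \eqref{schur} after halving $c$. The diagonal entry at $n$ is the function
$g$ of the box formed by the neighbors of $n$, so \eqref{compare} applies to it.
The last claim follows from the block inversion formula.
\end{proof}

\begin{lemma}\label{lem:move}
With $r,\delta$ as above, let $w'\in\cA$ and $\|w'-w\|_h\leq\delta$. Let
$X_j\subset(-r/2,r/2)$ be sets of constant finite cardinality, not all empty, and
let the points within each $X_j$ be at visible distances from each other. Suppose
that for every visible $s$ the function $g_j(x,0;w')$ is visible on
$\{x\in(-r,r):\dist(x,X_j)\geq s\}$. Then $w'$ and the phases $z_j+x$, $x\in X_j$,
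form a chart, and $\Lambda_j$ is a box for $z_j+x$.
\end{lemma}

\begin{proof}
Independence follows from \eqref{indep}, and the boxes persist by stability. For
small visible $s$, the set $S'=S(\theta,s)$ formed with the new phases is
contained in $S$. On $S\setminus S'$ the diagonal in \eqref{schur}, with
$\zeta=E=0$, is visible. So $\cJ$ has a tame inverse there, and
Lemma~\ref{lem:schur} applies.
\end{proof}

Analytic perturbations cannot be localized in $\theta$. Nevertheless they control
the curves $e_j$ independently, to any fixed order.

\begin{theorem}\label{thm:control}
Consider a chart with orders $\nu_j\geq1$, with any choice of boxes, and a
constant $M$. Let $P_j$ be the Taylor polynomial of $e_j(\cdot\,;w)$ of degree
less than $M$. There is a regular map $(R,\xi)\mapsto w_{R,\xi}$, where
$R=(R_1,\dots,R_d)$ are polynomials of degree less than $M$ and $\xi\in\C^d$,
defined on a ball of visible radius around $(P,0)$, such that $w_{P,0}=w$ and
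\[
 e_j(\xi_j+x;w_{R,\xi})=R_j(x)+O(x^M),\qquad j=1,\dots,d.
\]
In particular $\|w_{R,\xi}-w\|_h\leq B(|R-P|+|\xi|)$.
\end{theorem}

\begin{proof}
Let $N=\lceil K\ell\rceil$ with $K$ a large constant. For $0\leq s<M$ define real
trigonometric polynomials
\[
 T_j(\theta)=\prod_{\substack{1\leq i\leq d,\ |n|\leq N\\ (i,n)\neq(j,0)}}
 \big(2\sin\pi(\theta-z_i-n\alpha)\big)^{2M},\qquad
 f_{j,s}(\theta)=T_j(\theta)\sin^s2\pi(\theta-z_j).
\]
Their degree is $O(K\ell)$. By (F4) and Bernstein's inequality, $f_{j,s}$ and its
first $M$ derivatives are bounded on $\R$ by $\E^{o(\ell)}\leq\rho^{-1}$. Hence
$\|f_{j,s}\|_h$ is tempered. By (F4) and \eqref{indep},
$T_j(z_j)\geq\rho\,r_0^{2Md}$.

The derivative of $e_i(x;w')$ at $w'=w$ in the direction $f_{j,s}$ is
\be\label{var}
 \sum_nf_{j,s}(z_i+n\alpha+x)\,\Phi_i(n,x),\qquad
 \Phi_i(n,x)=\frac{\phi_i(n)^2}{\sum_{n'}\phi_i(n')^2}\bigg|_{E=e_i(x)}.
\ee
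The first $M$ Taylor coefficients of $\Phi_i(n,\cdot)$ are bounded by
$B\E^{-c|n|}$, and $\Phi_i(0,0)\geq1/B$, with $B$ independent of $K$.

Consider the $dM\times dM$ matrix of Taylor coefficients of \eqref{var} of degree
less than $M$. The terms with $|n|\leq N$ and $(i,n)\neq(j,0)$ contribute nothing.
The terms with $(i,n)=(j,0)$ give a triangular matrix with diagonal entries
$(2\pi)^sT_j(z_j)\Phi_j(0,0)$. Its inverse is bounded by $\rho^{-A}$, and the
remaining terms are bounded by $\rho^{-A}\rho^{cK}$, with $A$ independent of $K$.
For large $K$ the whole matrix therefore has a tempered inverse. Now apply the
implicit function theorem to the coefficients $t_{j,s}$ in
$w'=w+\sum t_{j,s}f_{j,s}$.
\end{proof}

\begin{corollary}\label{cor:control}
\emph{(i)} Suppose that the chart is simple and $M\geq2$. If $(R,\xi)$ is real
and within a small visible distance of $(P,0)$, and all $R_j(0)=0$, then
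$(w_{R,\xi};z_1+\xi_1,\dots,z_d+\xi_d)$ is a simple chart and
$\|w_{R,\xi}-w\|_h\leq\rho$.

\emph{(ii)} Given a chart with orders $\nu_j\geq1$, there is a simple chart with
$\sum_j\nu_j$ phases whose potential is within $\rho$ of $w$.
\end{corollary}

\begin{proof}
(i) On $(-r,r)$ the function $g_j(\cdot,0;w_{R,\xi})$ has a visible derivative,
and it vanishes at $\xi_j$. Apply Lemma~\ref{lem:move} with $X_j=\{\xi_j\}$.

(ii) Take $M>\max_j\nu_j$ and $\xi=0$. Let $a_j$ be the visible coefficient of
$x^{\nu_j}$ in $P_j$. Obtain $R_j$ from $P_j$ by replacing its terms of degree at
most $\nu_j$ with $a_j\prod_{s=1}^{\nu_j}(x-s\eta)$. Then
\[
 e_j(x;w_{R,0})=a_j\prod_{s=1}^{\nu_j}(x-s\eta)+O(B|x|^{\nu_j+1}),
\]
with $B$ independent of $\eta$. Choose first $r$ and then $\eta$ small visible.
On $|x|\leq r$, outside the discs $|x-s\eta|<\eta/3$, the first term dominates.
By Rouch\'e's theorem each of these discs contains exactly one zero $x_s$, which
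is real by symmetry. The minimum principle gives $|e_j(x)|\geq|x-x_s|/B'$ in that
disc, with $B'$ tempered. Apply Lemma~\ref{lem:move} with $X_j=\{x_s\}_s$.
\end{proof}

\section{Tangencies and tunneling}\label{sec:tan}

\begin{definition}
Let $m\geq1$ be constant. A simple chart with $d\geq3$ has \emph{contact $m$} if
the Taylor coefficients of $e_1-e_2$ of degree less than $m$ are negligible.
\end{definition}

Every simple chart with $d\geq3$ has contact $1$. We first show how to put two
phases into an exact, isolated resonance.

\begin{lemma}\label{lem:res}
Given a simple chart, an index $j\neq1$ and a constant $M\geq2$, one can move the
phases, and change the potential by at most $\rho$, so that the following holds.
The result is a simple chart, and the polynomials $P_i$ change negligibly. There
are a long tempered integer $k>0$ and a visible $r_1$ such that $z_j=z_1+k\alpha$
and
\be\label{isol}
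 \|z_i-z_{i'}-n\alpha\|\geq r_1\qquad\text{for }|n|\leq k^2,
\ee
unless $(i,i',n)$ is $(i,i,0)$, $(j,1,k)$ or $(1,j,-k)$.
\end{lemma}

\begin{proof}
Corollary~\ref{cor:control}(i), with $R_i=P_i-P_i(0)$, lets us move each phase
freely by up to some visible $\delta<r_0$. By Dirichlet's theorem and \eqref{dc},
the points $n\alpha$ with $1\leq n\leq C\delta^{-\tau}$ are $\delta$-dense. So we
can move $z_j$ to $z_1+k\alpha$ with $k$ tempered, and $k>N_0$ by \eqref{indep}.
For small visible $r_1$, the bound \eqref{isol} follows from \eqref{dc} if $i=i'$
or $i,i'\in\{1,j\}$. Place the other phases one at a time. Each has to avoid a
set of measure at most $2r_1d(2k^2+1)<\delta$.
\end{proof}

In such a chart we take for $\Lambda_i$ the interval between the neighbors of $0$
in $S(z_i,r)$, for one small visible $r$. By \eqref{isol},
\[
 \Lambda_1=(-N_-,k),\qquad\Lambda_j=(-k,N_+),\qquad N_\pm>k^2,
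\]
and the other boxes contain $[-k^2,k^2]$. Put $\Lambda=(-N_-,k+N_+)$. The Schur
complement of $(H_{w',z_1+x}-E)|_\Lambda$ onto $\{0,k\}$ is exactly
\be\label{block}
 \begin{pmatrix}g_1&\beta\\ \beta&g_j\end{pmatrix},\qquad
 \beta=\frac{\pm1}{\det(H_{w',z_1+x}-E)|_{(0,k)}}.
\ee
We denote its determinant by $\Delta(x,E;w')$. On a ball of visible radius,
\be\label{beta}
 \E^{-C_0k}\leq|\beta|\leq B\E^{-ck},\qquad|\nabla\beta|\leq B|\beta|.
\ee
The lower bound is the trivial estimate of the determinant, so \emph{$C_0$
depends only on a bound for $\|w\|_h$}. The upper bound holds because $-\beta$ is
a corner entry of the tame inverse $G$ on $(0,k)$. The last bound holds because a
change $V$ of the diagonal changes $\ln\beta$ by $-\tr GV$ to first order, and $k$
is tempered.

The next theorem is the main step.

\begin{theorem}\label{thm:raise}
Suppose that $w$ has a chart with contact $m$ at scale $\ell$. Then, along a
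subsequence, there are potentials $\hat w$ with $\|\hat w-w\|_h\to0$ that have a
chart with contact $m+1$ at some scale $\hat\ell\to\infty$.
\end{theorem}

\begin{proof}
\emph{Step 1: preparation.} Take $M=m+1$. Let $a$ be the coefficient of $x^m$ in
$e_1-e_2$, and let $s=e_3'(0)-e_2'(0)$. By Corollary~\ref{cor:control}(i) we can
arrange, keeping the contact, that $a$ is visible and that $e_3'(0)$ is at a
visible distance from $e_1'(0)$ and $e_2'(0)$.

We can also arrange that $as<0$. If $m=1$, permute the labels $1,2,3$ so that
$e_2'(0)$ is the middle slope. If $m\geq2$, exchanging the labels $1$ and $2$
reverses the sign of $a$ and changes $s$ negligibly.

Apply Lemma~\ref{lem:res} with $j=3$ and use the boxes described after it. This
changes $a$ and $s$ negligibly, and we keep all the notation. Define $\sigma>0$ by
\be\label{sigma}
 as\,\sigma^{m+1}=-\frac{\beta^2}{U_1U_3}(0,0;w).
\ee
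By \eqref{beta}, $\sigma$ is negligible.

\emph{Step 2: the tangency.} For $F=(F_0,\dots,F_m)$ in a fixed large ball of
$\C^{m+1}$, put $R_i=P_i-P_i(0)$ for $i\neq1,3$, and
\[
 R_1=R_2+ax^m+a\sum_{n<m}\sigma^{m-n}F_nx^n,\qquad R_3=P_3-P_3(0)+s\sigma F_m.
\]
Then $R-P$ is negligible, so $w_F=w_{R,0}$ is negligibly close to $w$. On the
curve $E=e_2(x;w_F)$ we have
\[
 \frac{\Delta}{U_1U_3}=(e_1-e_2)(e_3-e_2)-\frac{\beta^2}{U_1U_3}.
\]
Substitute $x=\sigma X$ with $|X|\leq1$, and divide by $as\,\sigma^{m+1}$. By
\eqref{sigma} and the last bound in \eqref{beta}, the right side becomes
\be\label{model}
 (X^m+F_{m-1}X^{m-1}+\dots+F_0)(X+F_m)+1+O(\eps).
\ee
The error is holomorphic in $(X,F)$ and real at real points.

At $F^*=(1,\dots,1,-1)$ the main term of \eqref{model} equals $X^{m+1}$. Its
derivative in $F$ at $F^*$ is
\[
 \dot F\mapsto(X-1)\sum_{n<m}\dot F_nX^n+\dot F_m(X^m+\dots+1).
\]
This map is injective, as one sees by first setting $X=1$. It is therefore a
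bijection onto the polynomials of degree at most $m$. By the inverse function
theorem there is a real $F$ near $F^*$ for which the Taylor coefficients of
\eqref{model} of degree at most $m$ vanish exactly. Put $\hat w=w_F$, and from now
on evaluate everything at $\hat w$. We have obtained
\be\label{tang}
 e_2(0)=0,\qquad\Delta(x,e_2(x))=O(x^{m+1}).
\ee
Since $\hat w-w$ is negligible, $(\hat w;z_1,\dots,z_d)$ is still a simple chart
at scale $\ell$.

\emph{Step 3: the new phases.} Let $r$ be small visible. By \eqref{order},
$\Delta(x,0)=x^2q_1(x)q_3(x)+O(\eps)$ on $|x|\leq2r$. By Rouch\'e's theorem
$\Delta(\cdot,0)$ has exactly two zeros there, both negligible. One of them is
$0$, so the other one, $x_*$, is real. By the maximum principle,
\be\label{factor}
 \Delta(x,0)=x(x-x_*)V(x),\qquad V\text{ and }1/V\text{ tempered}.
\ee

Pass to a subsequence on which $k$ increases, and take the new scale
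$\hat\ell=k$. We use the prefix ``$k$-'' for notions at this scale. Since $k$ is
long, tempered and visible quantities are $k$-tempered and $k$-visible,
respectively. In addition $\beta$ is $k$-visible, $k$ is $k$-short, and $k^2$ is
$k$-long.

For $E=0$ and $x\in\{0,x_*\}$ we have $g_1g_3=\beta^2$. Hence
\be\label{vis}
 g_1(x,0)\text{ and }g_3(x,0)\text{ are $k$-visible at }x=0\text{ and at }x=x_*.
\ee
Put $\hat z_3=z_3+x_*$, and $\hat z_i=z_i$ for $i\neq3$. By \eqref{vis} and block
inversion, $\Lambda$ is a $k$-box for $\hat z_1$ and $\Lambda-k$ is a $k$-box for
$\hat z_3$. Their functions are
\[
 \hat g_1(x,E)=\frac{\Delta}{g_3}(x,E),\qquad
 \hat g_3(x,E)=\frac{\Delta}{g_1}(x_*+x,E).
\]
For $i\neq1,3$ we keep $\Lambda_i$, which is a $k$-box. These phases have order
one at the new scale, because $e_i(0)=0$ exactly.

By \eqref{tang} and \eqref{curve},
\be\label{newcontact}
 \hat e_1(x)=e_2(x)+O(x^{m+1}).
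\ee
Since $m\geq1$, the slope $\hat e_1'(0)=e_2'(0)$ is visible. So $\hat z_1$ has
order one. Moreover $-x_*V(0)=g_3(0,0)\,\partial_x\hat g_1(0,0)$, so $x_*$ is
$k$-visible. It follows that $\partial_x\hat g_3(0,0)=x_*V(x_*)/g_1(x_*,0)$ is
$k$-visible, and $\hat z_3$ has order one. Finally, the phases $\hat z_i$ are
$k$-independent: by \eqref{isol}, they satisfy \eqref{indep} with $|x_*|$ and
$k^2$ in place of $r_0$ and $N_0$.

\emph{Step 4: the new Green's function bound.} Let $S=S(\theta,r)$ be formed with
the old phases. By \eqref{isol}, $S$ splits into groups more than $k^2$ apart. A
group is either a pair $\{n,n+k\}$ with $\theta+n\alpha=z_1+x$, or a single site
$n$ with $\theta+n\alpha=z_i+x$ and $i\neq1,3$. In both cases $|x|<r$. By
\eqref{compare}, the Schur complement $\cJ$ of $H_{\hat w,\theta}$ onto $S$ is the
direct sum of the corresponding blocks \eqref{block} and $g_i$, evaluated at
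$(x,0)$, plus a matrix with entries bounded by $B\E^{-ck^2}\E^{-c|n-n'|}$. This
error is $k$-negligible.

Let $\hat r$ be small $k$-visible, and let $\hat S\subseteq S$ be the set
$S(\theta,\hat r)$ formed with the new phases. After $\hat S$ is deleted, each
remaining block is one of the following:
\begin{itemize}
\item the scalar $g_i(x,0)$, with $i\neq1,3$ and $|x|\geq\hat r$;
\item the matrix \eqref{block}, with $|x|\geq\hat r$ and $|x-x_*|\geq\hat r$;
\item the scalar $g_3(x,0)$ with $|x|<\hat r$, or $g_1(x,0)$ with
 $|x-x_*|<\hat r$.
\end{itemize}
By \eqref{order}, \eqref{factor} and \eqref{vis}, respectively, their inverses are
$k$-tempered. The groups have $k$-short diameter, so $\cJ$ has a $k$-tame inverse
on $S\setminus\hat S$. By block inversion, $H_{\hat w,\theta}$ has a $k$-tame
inverse on $\Z\setminus\hat S$. Thus $(\hat w;\hat z_1,\dots,\hat z_d)$ is a simple
chart at scale $k$, and it has contact $m+1$ by \eqref{newcontact}.
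\end{proof}

For a continuous function $\chi:\R\to[0,1]$ put
\[
 \Gamma_\chi(k;v)=\int_0^1\sup_{t\in\R}
 |\spr{\delta_0}{\E^{-\I tH_{v,\theta}}\chi(H_{v,\theta})\delta_k}|\,d\theta.
\]

\begin{theorem}\label{thm:tunnel}
Fix $v\in\cA$, $E_0\in\R$, and $\chi$ equal to one near $E_0$. Suppose that
$w\to v-E_0$ in $\cA$ and that $w$ has a chart with contact $m\geq2$. Then there
are $v'\to v$ in $\cA$ and $k\to\infty$ such that
\[
 \Gamma_\chi(k;v')\geq\E^{-(C_0/m+o(1))k},
\]
where $C_0$ depends only on $\|v-E_0\|_h$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:res} with $j=2$ and $M=m$, and use the boxes described after
it. By Theorem~\ref{thm:control}, a further negligible change of the potential
gives $e_1(0)=0$ and $|e_1(x)-e_2(x)|\leq B|x|^m$. Call the resulting potential
$w'$. Put $v'=w'+E_0$ and $\beta_0=|\beta(0,0;w')|$.

Let $\delta$ be small visible, and let
\[
 x\in\R,\qquad|x|\leq\delta\beta_0^{1/m},\qquad
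 \eta=\delta\beta_0,\qquad E=e_1(x)+\I\eta.
\]
Both $x$ and $E$ are negligible. At $(x,E)$ we have $|\beta|=(1+o(1))\beta_0$ by
\eqref{beta}, and $|g_1|,|g_2|\leq B(\eta+|x|^m)\leq\beta_0/2$ by \eqref{curve}.
Let $G_\Lambda$ and $G$ be the inverses of $H_{w',z_1+x}-E$ on $\Lambda$ and on
$\Z$. Inverting \eqref{block} gives
\[
 \frac1{3\beta_0}\leq|G_\Lambda(0,k)|\leq\frac3{\beta_0},\qquad
 |G_\Lambda(0,0)|\leq\frac3{\beta_0}.
\]
We have $G_\Lambda(0,n)=G_\Lambda(0,0)\phi_1(n)$ for $n\leq0$, and
$G_\Lambda(0,n)=G_\Lambda(0,k)\phi_2(n-k)$ for $n\geq k$. The resolvent identity
and $\|G\|\leq1/\eta$ therefore give
\[
 |G(0,k)-G_\Lambda(0,k)|\leq\frac{B\E^{-ck^2}}{\eta\beta_0}\to0.
\]
Hence $\eta|G(0,k)|\geq\delta/4$.

Write $H=H_{v',z_1+x}$. Since $\chi=1$ near $E_0$, the operator
$\eta G(1-\chi(H))$ has norm $O(\eta)$, which is negligible. Furthermore
\[
 \eta\,G\chi(H)=\I\eta\int_0^\infty
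 \E^{-\eta t}\E^{\I t(E_0+e_1(x))}\,\E^{-\I tH}\chi(H)\,dt.
\]
Thus $\sup_t|\spr{\delta_0}{\E^{-\I tH}\chi(H)\delta_k}|\geq\delta/5$. Integrating
in $x$ yields $\Gamma_\chi(k;v')\geq\frac25\delta^2\beta_0^{1/m}$. Now use
\eqref{beta}, and note that $\delta=\E^{-o(k)}$ because $k$ is long.
\end{proof}

\section{Wells and acceleration}\label{sec:wells}

We now construct charts from positivity of the Lyapunov exponent. Fix $v\in\cA$
and $E_\infty\in\R$ with $L:=L(E_\infty)>0$. Let $A_n$ be the transfer matrices of
$H_{w,\theta}u=0$. By (F1), (F2) and submultiplicativity, there are a neighborhood
$\mathcal N$ of $v-E_\infty$ in $\cA$ and $0<y_0<h/2$ such that
\be\label{growth}
 \E^{0.99Ln}\leq\sup_{\theta\in\R}\|A_n(\theta+\I y)\|\leq C\E^{1.01Ln},
 \qquad w\in\mathcal N,\ |y|\leq y_0,\ n\geq1.
\ee
The entries of $A_n$ are bounded by $\E^{Cn}$ in the strip. So there is a constant
integer $C_1\geq1$ such that each entry of $A_n(\cdot+\I y)$ differs on $\R$ by at
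most $1$ from a trigonometric polynomial of degree $C_1n$.

\begin{lemma}\label{lem:interp}
The following holds uniformly for $w\in\mathcal N$ and $|y|\leq y_0$.

\emph{(a)} If $\Psi_j=A_j(\theta+\I y)\Psi_0$ and $n/3\leq j\leq2n/3$, then
\[
 \|A_n(\theta+\I y)\|\,|\Psi_j|\leq C\E^{0.7Ln}(|\Psi_0|+|\Psi_n|).
\]

\emph{(b)} Let $D$ be a fixed odd number, let $n$ be large, and let
$C_1n/D\leq N\leq C_1n$. If $z_1,\dots,z_D$ satisfy
$\|z_i-z_{i'}-j\alpha\|\geq r_0$ for $i\neq i'$ and $|j|\leq2N$, then
\[
 \max_{i,\ |j|\leq N}\|A_n(z_i+j\alpha+\I y)\|\geq r_0^{D-1}\E^{0.9Ln}.
\]
\end{lemma}

\begin{proof}
(a) Write $A_n=A'A_j$, and complete $u=\Psi_j/|\Psi_j|$ to an orthonormal basis
$u,u'$. Then $A_n=(A'u)(u^*A_j)+(A'u')(u'^*A_j)$. Since $\det A_j=1$, we have
$|u'^*A_j|=|A_j^{-1}u|$. Hence
$\|A_n\||\Psi_j|\leq\|A_j\||\Psi_n|+\|A'\||\Psi_0|$, and \eqref{growth} applies.

(b) The $D(2N+1)$ nodes $\theta_a=z_i+j\alpha$ determine trigonometric polynomials
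of degree $C_1n$. By (F4), the Lagrange factors
$\prod_{b\neq a}\sin\pi(\theta-\theta_b)/\sin\pi(\theta_a-\theta_b)$ are bounded
on $\R$ by $r_0^{1-D}\E^{o(n)}$. Interpolate the polynomial approximations of the
entries of $A_n$, and compare with the lower bound in \eqref{growth}.
\end{proof}

Let $E_*\in\Sigma$ depend on $\ell$, with $E_*\to E_\infty$. Put $w=v-E_*$ and
$c_0=L/(100C_1)$.

\begin{definition}
A phase $z$ is a \emph{well} if $H_{w,z}\psi=0$ has a solution with $\psi(0)=1$
and $|\psi(n)|\leq B\E^{c_0|n|}$ for $|n|\leq N$, where $N$ is long.
\end{definition}

It suffices that the equation hold for $|n|\leq N$ up to an error
$\eps\E^{c_0|n|}$. Indeed, the exact solution with the same values at $0$ and $1$
differs from $\psi$ by at most $\eps\E^{C|n|}$, which is negligible on a smaller
interval of long radius.

\begin{lemma}\label{lem:finite}
Along no subsequence are there $D=6C_1+1$ independent wells.
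\end{lemma}

\begin{proof}
Suppose that $z_1,\dots,z_D$ are such wells. Take $N=\lceil K\ell\rceil$ and
$n=6N$. Lemma~\ref{lem:interp}(a) gives
$\|A_n(z_i-3N\alpha+j\alpha)\|\leq B\E^{(0.7L+c_0)n}$ for $|j|\leq N$, with $B$
independent of $K$. For a large constant $K$ this contradicts
Lemma~\ref{lem:interp}(b).
\end{proof}

\begin{theorem}\label{thm:chart}
Along a subsequence, $w$ has a chart whose phases have orders $\nu_j\geq1$.
\end{theorem}

\begin{proof}
By (F3) there is a well. By Lemma~\ref{lem:finite} we can choose a subsequence
with the largest possible number of independent wells $z_1,\dots,z_d$. Let
$r_0,N_0$ be as in \eqref{indep}, and let $\psi_j$ be the corresponding solutions.
We record two consequences of maximality.

(A) \emph{If $z$ is a well along a subsequence, then along a further subsequence
$\|z-z_j-n\alpha\|$ is negligible for some $j$ and some short $n$.}

Indeed, let $n_j$ minimize $\|z-z_j-n\alpha\|$ over $|n|\leq\ell^2$. By \eqref{dc}
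the other values are visible. We may assume that each $n_j$ is short or long, and
that each minimum is visible or negligible. If (A) failed, then $z,z_1,\dots,z_d$
would be independent.

(B) \emph{There is a constant $K$ with the following property. If
$H_{w,\theta}\psi=0$, $\psi(0)=1$ and $|\psi(n)|\leq2\E^{c_0|n|}$ for
$|n|\leq K\ell$, then $S(\theta,r_0/2)$ meets $[-K\ell,K\ell]$.}

Otherwise, choose counterexamples for $K=1,2,\dots$ at increasing scales. They
form a well that violates (A).

We claim that for small visible $r$ the inverse of $H_{w,\theta}$ on
$\Z\setminus S(\theta,r)$ exists and has entries bounded by $B\E^{-c_0|n-n'|}$. It
suffices to give a tempered $\ell^\infty$ bound for the inverses of the two
conjugates $\E^{\pm c_0n}H_{w,\theta}\E^{\mp c_0n}$ on each component $(a,b)$ of
this set. If there is no such bound, then along a subsequence one of these
matrices sends a unit vector of $\ell^\infty$ to a negligible one. Translate the
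maximum of this vector to the origin. We obtain a phase $\theta$, consecutive
points $a<0<b$ of $S(\theta,r)$, and a vector $u$ supported in $(a,b)$ with
\[
 u(0)=1,\qquad|u(n)|\leq\E^{c_0|n|},\qquad
 |H_{w,\theta}u(n)|\leq\eps\E^{c_0|n|}\quad(a<n<b).
\]
If $a$ and $b$ were both long, then $\theta$ would be a well, and (A) would give a
point of $S(\theta,r)$ in $(a,b)$. So we may assume that $a$ is short, the other
case being symmetric. Then $b$ is long. Moreover $|a|\leq K\ell$. Otherwise (B)
would give a point of $S(\theta,r_0/2)$ different from $a$ and at a short distance
from it, contrary to \eqref{indep}.

Write $\theta+a\alpha=z_j+x$ with $|x|<r$. Let $u_x$ solve $H_{w,z_j+x}u_x=0$ with
$u_x(0)=0$ and $u_x(1)=1$. For short $n\geq0$ we have
$u(a+n)=u(a+1)u_x(n)+O(\eps)$. Taking $n=-a$ shows that
$|u(a+1)|\geq\E^{-CK\ell}$. Hence $|u_x(n)|\leq\E^{CK\ell}\E^{c_0n}$ for short
$n\geq0$.

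Given a constant $K'$, we have $|u_x(n)-u_0(n)|\leq1$ for $0\leq n\leq K'\ell$,
provided that $r\leq\rho^{A}$ with $A=A(K')$. The solutions $u_0$ and $\psi_j$ have
Wronskian $\pm1$. Therefore
\[
 \|A_n(z_j)\|\leq B_1\E^{c_0n},\qquad0\leq n\leq K'\ell,
\]
where $B_1$ is tempered and independent of $K'$ and $r$. Take
$n=\lfloor K'\ell/(3C_1)\rfloor$. For $0\leq n'\leq2C_1n$,
\[
 \|A_n(z_j+n'\alpha)\|\leq\|A_{n+n'}(z_j)\|\,\|A_{n'}(z_j)\|
 \leq B_1^2\E^{0.05Ln}.
\]
If $K'$ was chosen large in terms of $B_1$, this contradicts
Lemma~\ref{lem:interp}(b) with $D=1$. So $(w;z_1,\dots,z_d)$ is a chart.

Suppose that every Taylor coefficient of some $g_j(\cdot,0)$ were negligible. By
Taylor's formula, $g_j(\cdot,0)$ would be negligible on the disc obtained by
shrinking its disc of regularity by the factor $\rho$. For small visible $\eta$,
the phases $z_j+s\eta$ with $1\leq s\leq6C_1+1$ would then be independent wells,
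with approximate solutions $\phi_j$. This contradicts Lemma~\ref{lem:finite}. So
along a subsequence each $z_j$ has an order $\nu_j\geq0$.

Not all orders vanish, since otherwise Lemma~\ref{lem:schur} with $S'=\emptyset$
would give $E_*\notin\Sigma$. Discard the phases of order zero by applying
Lemma~\ref{lem:move} with $w'=w$ and $X_j=\emptyset$ or $\{0\}$.
\end{proof}

\begin{theorem}\label{thm:count}
The chart of Theorem~\ref{thm:chart} satisfies
\[
 2\omega(E_*)\leq\sum_j\nu_j\leq2\omega(E_\infty).
\]
If it is simple, then exactly half of the slopes $e_j'(0)$ are positive.
\end{theorem}

\begin{proof}
Take $r$ small visible, so that \eqref{order} holds on $|x|\leq2r$ with
$|q_j'/q_j|\leq\rho/r$. Take $\delta$ small visible as in Lemma~\ref{lem:schur},
and put $y=\rho\min(r,\delta^2)$. Let $I$ be the open interval between two points
of $S=S(\theta,r)$. For fixed $\ell$ we will let its right endpoint tend to
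infinity. For $|\zeta|\leq\delta$,
\be\label{det}
 \det H_{w,\theta+\zeta}|_I
 =\det H_{w,\theta+\zeta}|_{I\setminus S}\cdot\det\cJ|_{I\cap S}.
\ee

The first factor is a constant times $\E^{F(\zeta)}$, where
$F(\zeta)=\tr\ln(1+GV_\zeta)$. Here $G$ is the inverse of $H_{w,\theta}$ on
$I\setminus S$, and $V_\zeta$ is the change of potential, so that
$\|GV_\zeta\|\leq1/2$. The function $F$ is holomorphic, real for real $\zeta$, zero
at $0$, and bounded by $|I|$. Hence, for $\zeta=\I y$ and $\zeta=2\I y$,
\[
 |\Re F(\zeta)|\leq C|I|y^2/\delta^2\leq C\rho y|I|.
\]

For these two values of $\zeta$ the diagonal in \eqref{schur} is visible, so
\[
 \ln\big|\det\cJ|_{I\cap S}\big|=\sum_{n\in I\cap S}
 \big(\nu_{j(n)}\ln|x_n+\zeta|+\ln|q_{j(n)}(x_n+\zeta)|\big)+O(\eps|I|).
\]
Also, the inverse of $H_{w,\theta+\zeta}|_I$ is bounded independently of $I$. By
Cramer's rule the left side of \eqref{det} is then comparable to the norm of the
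transfer matrix across $I$. So for almost every $\theta$ its exponential growth
rate is $L(E_*,|\zeta|)$.

Subtract the expressions for $\zeta=2\I y$ and $\zeta=\I y$. Each term
$\ln|q_j|$ changes by at most $\rho y/r$, and $S$ has density $2dr$. By
equidistribution of the $x_n$,
\[
 L(E_*,2y)-L(E_*,y)
 =\sum_j\nu_j\int_{-r}^r\ln\frac{|x+2\I y|}{|x+\I y|}\,dx+o(y)
 =\pi y\Big(\sum_j\nu_j+o(1)\Big).
\]
By convexity and evenness, for every fixed $y_1\in(0,h)$,
\[
 2\pi\omega(E_*)\leq\frac{L(E_*,2y)-L(E_*,y)}{y}
 \leq\frac{L(E_*,y_1)-L(E_*)}{y_1-y}.
\]
The lower bound for $\sum_j\nu_j$ follows because $\omega(E_*)$ is an integer. For
the upper bound let $\ell\to\infty$, using (F2), and then let $y_1\to0$.

Now let the chart be simple, and take $\zeta=\pm y$. The number of negative
eigenvalues of $H_{w,\theta+\zeta}|_I$ is the sum of those of
$H_{w,\theta+\zeta}|_{I\setminus S}$ and $\cJ|_{I\cap S}$. The first summand does
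not depend on $\zeta\in[-y,y]$, since that matrix stays invertible. By
\eqref{schur}, the second has density
\[
 \sum_j\big|\{x\in(-r,r):q_j(0)(x+\zeta)<0\}\big|+O(\eps)
 =dr-\zeta\sum_j\operatorname{sign}e_j'(0)+O(\eps).
\]
The total density is the integrated density of states at $E_*$, which is
independent of the phase. As $y$ is visible, the sum of the signs is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a countable family of continuous functions $\chi:\R\to[0,1]$. We require
it to contain $\chi\equiv1$ and, for each open interval $J$ and each $E\in J$, a
function supported in $J$ and equal to one near $E$. By Fatou's lemma
$\Gamma_\chi(k;\cdot)$ is lower semicontinuous. Hence the sets
\[
 \mathcal O_{\chi,n}=\{v\in\cA:\ \Gamma_\chi(k;v)>\E^{-k/n}
 \text{ for some }k\geq n\}
\]
are open, and their boundaries are closed and nowhere dense. Let $\cR$ be the
complement of the union of these boundaries. It is a dense $G_\delta$ set.

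Let $v\in\cR$, with $L(E)>0$ and $\omega(E)\geq2$, and let $\chi$ be a member of
the family that equals one near $E$. By (F1), $E\in\Sigma$. Apply
Theorems~\ref{thm:chart} and \ref{thm:count} with $E_*=E_\infty=E$, and then
Corollary~\ref{cor:control}(ii). This gives potentials converging to $v-E$ that
have a simple chart with at least four phases, hence with contact $1$. Applying
Theorem~\ref{thm:raise} $m-1$ times gives potentials converging to $v-E$ that have
a chart with contact $m$.

The constant $C_0$ in Theorem~\ref{thm:tunnel} does not depend on $m$. Taking
$m>C_0n+1$, we see that $v$ lies in the closure of $\mathcal O_{\chi,n}$. Since
$v\in\cR$, it lies in $\mathcal O_{\chi,n}$ itself, for every $n$. For
$\chi\equiv1$ this is \eqref{fail}. For $\chi$ supported in $J$ we have
$\Gamma_\chi(k;v)\leq Q_J(k)\leq1$, so $\gamma(J)=0$.
\end{proof}

\section{Acceleration one}\label{sec:one}

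When $\omega\leq1$ there are at most two eigenvalue curves, and two curves have
slopes of opposite sign. This excludes tangencies.

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Suppose that $\gamma(J)=0$. Then there is a sequence $k\to\infty$ along which
\[
 \ell:=\max(\ln k,-\ln Q_J(k))=o(k).
\]
At this scale $k$ is long and tempered, and $Q_J(k)\geq\rho$. Consider the measure
$Q(X)=Q_{X\cap J}(k)$. There is $E_*\in\Sigma\cap J$ such that
\be\label{dens}
 Q\big((E_*-\delta,E_*+\delta)\big)\geq\rho^2\delta
 \qquad\text{for all }0<\delta\leq1.
\ee
Otherwise we could cover $\Sigma\cap J$ by finitely many intervals violating
\eqref{dens}, with no point in more than two of them, and get
$Q_J(k)\leq C\rho^2$.

Along a subsequence $E_*\to E_\infty\in J$, and $w=v-E_*$ has a chart by
Theorem~\ref{thm:chart}. By Theorem~\ref{thm:count}, either $d=1$, or the chart is
simple with $d=2$ and $e_1'(0)e_2'(0)<0$. Take $r$ and $\delta$ small visible as in
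Lemma~\ref{lem:schur}, with $4r<\kappa(2k)^{-\tau}$. Let $\eps_0$ be the negligible
factor in \eqref{schur}. For real $|E|\leq\delta$, call $n\in S(\theta,r)$
\emph{resonant} if $|g_{j(n)}(x_n,E)|\leq\sqrt{\eps_0}$.

Let $H_{w,\theta}u=Eu$. Then
$|u(n_0)|\leq B\sum_{n\in S}\E^{-c|n-n_0|}|u(n)|$ for every $n_0$, and
$\cJ(u|_S)=0$. Use the latter equation at each nonresonant site. It follows that,
if there is no resonant site within $k/4$ of $n_0$, then
\be\label{small}
 |u(n_0)|\leq\eps\sum_n\E^{-c|n-n_0|/2}|u(n)|.
\ee

Let $\mathcal E$ be the set of $E\in[-\delta,\delta]$ such that, for some $\theta$,
there are resonant sites $n,n'$ with $|n|\leq k/4$ and $|n'-k|\leq k/4$. For such
sites write $\theta+n\alpha=z_i+x$ and $\theta+n'\alpha=z_j+x'$. Then
\[
 z_j-z_i-(n'-n)\alpha=x-x'\pmod1,\qquad|x-x'|<2r.
\]
By \eqref{dc} and the choice of $r$, we have $i\neq j$, and $n'-n$ is determined by
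$(i,j)$. Hence $x-x'=\xi_{ij}$ is also determined by $(i,j)$. By \eqref{curve},
both $e_i(x)-E$ and $e_j(x-\xi_{ij})-E$ are negligible. The two slopes are visible
and have opposite signs. So $x$, and with it $E$, is confined to an interval of
negligible length. Thus $E_*+\mathcal E$ is covered by two intervals $X_1,X_2$ of
negligible length.

By the Cauchy--Schwarz inequality, $Q(X_s)$ is at most the density of states
measure of $X_s$. This is negligible along a subsequence. Indeed, if $X_s$ meets
$\Sigma$, apply Theorem~\ref{thm:chart} at a point of $X_s\cap\Sigma$. For every
small visible $r'$, deleting a set of sites of density $O(r')$ then removes all
spectrum from $X_s$. By interlacing, the density of states of $X_s$ is $O(r')$.

For the other energies use the Weyl--Titchmarsh expansion
\[
 d\mu_{n,n'}=\big(u_1(n)u_1(n')+u_2(n)u_2(n')\big)\,d\mu_\theta,
\]
where $\mu_\theta$ is a positive measure and $u_1,u_2$ are real solutions
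depending on the energy. By Cauchy--Schwarz,
$\int\sum_s|u_s(n)u_s(n')|\,d\mu_\theta\leq1$ for all $n,n'$. Outside $\mathcal E$,
the bound \eqref{small} holds with $n_0=0$ or with $n_0=k$. Hence
$Q\big((E_*-\delta,E_*+\delta)\setminus(X_1\cup X_2)\big)$ is negligible too. This
contradicts \eqref{dens}.
\end{proof}

\section{Persistence of acceleration}\label{sec:open}

Acceleration is only upper semicontinuous. We show that under a small
perturbation it can drop only on a set of energies of small measure.

\begin{theorem}\label{thm:open}
The set of $v\in\cA$ for which $\{E:L(E)>0,\ \omega(E)\geq2\}$ has positive
Lebesgue measure is open.
\end{theorem}

\begin{proof}
Let $v_0$ be in this set. Choose a compact set $X$ of such energies, of positive
measure, so close to one of its points $E_\infty$ that $v-E\in\mathcal N$ for all
$E\in X$ and all $v$ near $v_0$. Here $\mathcal N$ is the neighborhood of
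$v_0-E_\infty$ from Section~\ref{sec:wells}. For such $v$, let $X(Y)$ be the set of
$E\in X$ for which $L(E,\cdot)$ has a corner in $[Y/2,Y]$. We claim that, uniformly
in $v$,
\be\label{corner}
 |X(Y)|\leq Y^{1/4}\qquad\text{for small }Y.
\ee
Assume this, and fix a small $Y$ with $\sum_{j\geq0}(2^{-j}Y)^{1/4}<|X|$. For $v_0$
we have $L(E,Y)-L(E)\geq4\pi Y$ on $X$. By (F2), for $v$ near $v_0$ we have $L>0$
and $L(E,Y)-L(E)>3\pi Y$ on $X$. By \eqref{corner}, $L(E,\cdot)$ is affine on
$[0,Y]$ for a set of $E\in X$ of positive measure. On that set $\omega(E)\geq2$.

To prove \eqref{corner}, let $E\in X(Y)$ have a corner at $y\in[Y/2,Y]$. Take the
bounded solution $\psi$ provided by (F1) and (F3), and put
$n=\lceil15L^{-1}\ln(1/Y)\rceil$. By Lemma~\ref{lem:interp}(b) with $D=1$, on each
side of the origin and within distance $(2C_1+1)n$ there is a stretch of $n$ sites
whose transfer matrix has norm at least $\E^{0.9Ln}$. By
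Lemma~\ref{lem:interp}(a), $\psi=O(Y^3)$ at two consecutive sites in the middle of
each stretch. Cut $\psi$ off there and translate it. With $N=(4C_1+2)n$ and
$M(z)=H_{v,z}|_{[1,N]}$, we obtain
\be\label{quasi}
 \|(M(z)-E)^{-1}\|\geq Y^{-2}\qquad\text{for some $z$ with }Y/2\leq\Im z\leq Y.
\ee

Let $E_i(z)$ be the eigenvalues of $M(z)$. The discriminant
$\mathcal D=\prod_{i<j}(E_i-E_j)^2$ is periodic, holomorphic, and bounded by
$\E^{CN^2}$ in the strip. For real $z$ the normalized eigenvectors satisfy
$|\varphi_i(1)\varphi_i(N)|\prod_{j\neq i}|E_i-E_j|=1$, so $\mathcal D\geq1$ on
$\R$. By Jensen's formula $\mathcal D$ has at most $CN^2$ zeros modulo $1$ with
$|\Im z|\leq h/2$.

Put $\delta=Y^{1/3}$, and fix a grid of $O(1/Y)$ real phases with spacing at most
$Y$. The point $z$ in \eqref{quasi} is within $2Y$ of a grid point $\theta$.

If $\theta$ is within $\delta$ of a zero $z'$ of $\mathcal D$, then $E$ is within
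$C\delta$ of an eigenvalue of the self-adjoint matrix $M(\Re z')$. These energies
have total measure at most $CN^3\delta$.

Otherwise the eigenvalues $E_i$ and their eigenprojections $\Pi_i$ are holomorphic
in the disc of radius $\delta$ around $\theta$. By Harnack's inequality,
$|\mathcal D|\geq\E^{-CN^2}$ on the disc of radius $\delta/2$. The formula
$\Pi_i=\prod_{j\neq i}(M-E_j)/(E_i-E_j)$ gives $\|\Pi_i\|\leq\E^{CN^2}$ there. On
the real axis $\|\Pi_i\|=1$. So the two-constants theorem yields
$\ln\|\Pi_i(z)\|\leq CN^2Y/\delta\leq1$. By \eqref{quasi},
$|E-E_i(z)|\leq3NY^2$ for some $i$. Since $E_i$ is bounded by a constant,
\[
 E=E_i(\theta)+E_i'(\theta)(z-\theta)+O(Y^2/\delta^2).
\]
Taking imaginary parts shows that $E_i'(\theta)=O(Y/\delta^2)$. Hence
$E=E_i(\theta)+O(Y^2/\delta^2)$. Summing over $i$ and over the grid, we find that
these energies have total measure at most $CNY/\delta^2$.

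Altogether $|X(Y)|\leq CN^3Y^{1/3}$ with $N=O(\ln(1/Y))$, which proves
\eqref{corner}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The potential $v_0=2\lambda\cos2\pi p\theta$ defines the almost Mathieu operator
with frequency $p\alpha$ and phase $p\theta$. Its spectrum has measure
$4(\lambda-1)$ \cite{jkr}. Moreover $L(E)\geq\ln\lambda$ for all $E$, and
$L(E,y)=\ln\lambda+2\pi p|y|$ on the spectrum \cite{bj02,av}. Thus $\omega=p$ on a
set of positive measure.

By Theorem~\ref{thm:open}, every $v$ near $v_0$ has an energy with $L>0$ and
$\omega\geq2$. By (F2), and the trivial lower bound for large $|E|$, it also has
$L\geq\frac12\ln\lambda$ everywhere. Anderson localization for almost every phase
follows from \cite[Theorem 1.1]{gj}. For $v\in\cR$, Theorem~\ref{thm:main} gives
\eqref{fail}.
\end{proof}

\end{document}
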